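\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{proof}[1][\relax]%
  {\paragraph{Proof\ifx#1\relax\else~of #1\fi}}%
  {~\hfill$\square$\par\bigskip}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\calP}{\mathcal P}
\newcommand{\calE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf On the spin and charge gaps of the dimerized Hubbard chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The half-filled Hubbard chain with alternating hopping amplitudes is shown to have a spin gap, a charge gap and a one-particle gap, for every interaction strength and every non-zero alternation. The proof uses an operator version of the parafermionic observable with imaginary spin that Beffara, Duminil-Copin and Smirnov introduced for random-cluster models. No perturbation theory or positive association is needed. Excitations carrying neither spin nor charge are not covered.
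\end{abstract}

\section{Introduction}

\subsection{Motivation}

The Hubbard chain with alternating hopping amplitudes is the standard model of interacting electrons on a dimerized polymer such as polyacetylene \cite{SSH79,Hir83,LN95}. It also serves as the basic example of an interacting topological insulator \cite{MENG12,Tas23}. On a ring of even length $L$, its Hamiltonian is
\begin{equation}\label{eq:H}
H=-\sum_{j=1}^L\sum_{\sigma=\uparrow,\downarrow}t_j\big(c^\dagger_{j,\sigma}c_{j+1,\sigma}+c^\dagger_{j+1,\sigma}c_{j,\sigma}\big)
+U\sum_{j=1}^L\big(n_{j,\uparrow}-\tfrac12\big)\big(n_{j,\downarrow}-\tfrac12\big),
\end{equation}
where $t_j=t_+>0$ for odd $j$ and $t_j=t_->0$ for even $j$.

For $t_+=t_-$ the chain is integrable. When $U>0$, the Bethe ansatz finds a gap for charge excitations and none for spin excitations \cite{LW68,EFGKK05}. For $t_+\ne t_-$ there is no exact solution. Field theory and numerics indicate that both gaps are then open for all $U$, however weak the alternation \cite{CF79,MENG12}. In other words, no interaction can turn the dimerized insulator into a conductor of spin or charge.

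Proofs were available in three limiting regimes. If $|U|$ is small enough in terms of the alternation, one can use the stability of gapped free fermions \cite{Has19,DS19}. If one of the amplitudes is small enough, the chain is a perturbation of independent dimers \cite{Yar06}. Finally, the limit $U\to\infty$ is the alternating Heisenberg chain, which is represented by an off-critical random-cluster model with $q=4$ \cite{AN94}. Exponential decay is known for such models \cite{BD12,BDS15}. To our knowledge, no result covers weak alternation at a fixed $U\neq0$.

This article treats all values of the parameters by adapting the method of \cite{BDS15}. The observable of that paper weights an interface by a \emph{real} exponential of its winding, which makes it positive. It obeys a local relation, and away from criticality this relation has a defect of constant sign. Summing the relation therefore bounds the mass of the observable in a region by its flux through the boundary, and exponential decay follows.

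\subsection{Statement of the results}

We first consider the open chain with an even number $R$ of sites. Let $\calE_R(h)$ be the lowest eigenvalue of $H-hS^z$ on the whole Fock space, where $S^z=\frac12(N_\uparrow-N_\downarrow)$. The energy gained per site in the magnetic field $h\ge0$ is
$$g(h)=\lim_{R\to\infty}\frac{\calE_R(0)-\calE_R(h)}{R}.$$
A chain with positive spin susceptibility has $g(h)$ of order $h^2$. The observable rules this out. Throughout the paper, $\kappa=1/20$.

\begin{theorem}\label{thm:gain}
Let $U>0$ and $t_+\ne t_-$. There are arbitrarily small $h>0$ such that $g(h)\le h^{2+\kappa}$.
\end{theorem}

This estimate is strong enough to start a Peierls argument, which gives our main result. On the ring we use the closed-shell boundary condition $c_{L+1,\sigma}=(-1)^{L/2+1}c_{1,\sigma}$. It is periodic for $L\equiv2$ and antiperiodic for $L\equiv0\pmod 4$. Let $E_L(N_\uparrow,N_\downarrow)$ be the lowest energy of \eqref{eq:H} with the given numbers of electrons.

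\begin{theorem}\label{thm:gap}
Let $U\in\mathbb R$ and $t_+\ne t_-$. There exist $\gamma>0$ and $L_0\equiv2\pmod4$ such that, for every multiple $L$ of $L_0$,
$$E_L(N_\uparrow,N_\downarrow)\ge E_L(\tfrac L2,\tfrac L2)+\gamma\qquad\text{for all }(N_\uparrow,N_\downarrow)\ne(\tfrac L2,\tfrac L2).$$
\end{theorem}

The choices $(\frac L2+1,\frac L2-1)$, $(\frac L2+1,\frac L2+1)$ and $(\frac L2+1,\frac L2)$ give the spin gap, the charge gap and the one-particle gap. Recall that $H$ commutes with two actions of $SU(2)$, the spin and the pseudospin, whose $z$-components are $S^z$ and $\frac12(N_\uparrow+N_\downarrow-L)$.

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{thm:gap}, the ground state is unique. Every eigenstate whose energy exceeds the ground state energy by less than $\gamma$ is a singlet for both actions. If $\omega$ is an infinite-volume limit of these ground states, then
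$$\omega(A^*[H,A])\ge\gamma\,\omega(A^*A)$$
for every local operator $A$ that shifts $(N_\uparrow,N_\downarrow)$ by a fixed non-zero vector.
\end{corollary}

\paragraph{The observable.}
The spin of the electrons is carried by loops of weight $2$, so the relevant case of \cite{BDS15} is $q=4$. That case is deduced there from $q>4$ by stochastic domination, for which we have no substitute. We instead apply an observable with a small real exponent $\mu$ directly to the Hubbard chain. The defect of the local relation then has a main term of order $\mu$, with constant sign, and an error of order $\mu^2$. Positivity comes from Lieb's spin reflection positivity \cite{Lie89}. The main new difficulty is that, with this kind of positivity, the error is not automatically comparable to the observable. We prove a comparison that loses only a power of a logarithm.

Parafermionic observables are known to be currents of quantum groups \cite{BF91,IWWZ13}. Accordingly, the term of order $\mu$ in our observable is a generator of the Yangian symmetry found by Uglov and Korepin \cite{UK94} for the uniform chain. Integrable deformations of that symmetry appear in \cite{BGM12}. We use no result from these works.

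\subsection{Open questions}

\paragraph{1.} We do not prove a gap \emph{within} the singlet sector, so Theorem~\ref{thm:gap} is weaker than a full spectral gap. In the random-cluster model, such correlations are controlled by positive association.

\medbreak\textbf{Question 1.} Is the singlet sector gapped for all $U$ and all $t_+\neq t_-$?

\paragraph{2.} Our value of $\gamma$ is far from optimal. The prediction of \cite{CF79} corresponds to a spin gap of order $|t_+-t_-|^{2/3}$, up to logarithms. Critical exponents of the $q=4$ random-cluster model were recently studied in \cite{C+26}.

\medbreak\textbf{Question 2.} Determine the order of the spin gap as $t_+-t_-\to0$, for fixed $U>0$.

\paragraph{3.} The restriction to multiples of $L_0$ comes only from the chessboard estimate. It should be possible to remove it.

\paragraph{Organization of the paper.}
Section~\ref{sec:basic} sets up the two kinds of positivity that we use and defines the observable. Section~\ref{sec:relation} establishes the local relation and controls its error term. Theorem~\ref{thm:gain} is proved in Section~\ref{sec:proof}, and the other statements in Section~\ref{sec:proof2}.

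\section{Basic features of the model}\label{sec:basic}

From now on $U>0$, and we assume that $t_+>t_-$, which amounts to a translation. The constants $c,C,C_0,\dots$ are positive and depend only on $t_\pm$ and $U$.

\paragraph{Two copies of a spinless chain.}
Substitute $c_{j,\downarrow}\to(-1)^jc^\dagger_{j,\downarrow}$. Since $H$ conserves both particle numbers, we may let the two species commute. The Hilbert space becomes $\mathfrak F\otimes\mathfrak F$, where $\mathfrak F$ is the Fock space of spinless fermions $c_j$. With $z_j=2c_j^\dagger c_j-1$ and $\Pi_j=z_j\otimes z_j$, we have
\begin{equation}\label{eq:two}
H=K\otimes1+1\otimes K+V,\qquad K=-\sum_jt_j(c_j^\dagger c_{j+1}+c_{j+1}^\dagger c_j),\qquad V=-\frac U4\sum_j\Pi_j .
\end{equation}
On the ring, the particle numbers of the two copies are $(N,N')=(N_\uparrow,L-N_\downarrow)$. The spin operators are
$$S^z_j=\tfrac14(z_j\otimes1+1\otimes z_j),\qquad S^-=\sum_j(-1)^jc_j\otimes c_j,\qquad S^+=(S^-)^*,$$
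and $[S^+,S^-]=2S^z$. We also use the \emph{height} $M_j=\sum_{i<j}S_i^z$. On the open chain $\{1,\dots,R\}$, we set $t_0=t_R=0$.

All these operators are real in the occupation basis. On the open chain, the off-diagonal entries of $H$ are non-positive. By the Perron--Frobenius theorem, each sector $(N,N')$ then has a unique ground state.

On the ring, hops across the bond $(L,1)$ come with a sign. Let $H^{\rm b}$ be the matrix obtained by deleting these signs, which describes two chains of hard-core bosons. Our boundary condition is chosen so that $H=H^{\rm b}$ in the sector $(\frac L2,\frac L2)$.

\paragraph{Finite-size errors.}
Cutting one bond changes the lowest eigenvalue by a bounded amount. Hence $\calE_R(h)$ is additive in $R$ up to a bounded error, the limit $g(h)$ exists, and
\begin{equation}\label{eq:cut}
\big|\calE_R(0)-\calE_R(h)-Rg(h)\big|\le C_0
\end{equation}
for all $h\ge0$ and all even $R$. The same bound holds for $H^{\rm b}$ on the ring. By spin-flip symmetry, $\calE_R(h)\le\calE_R(0)$, so that $0\le g(h)\le h/2$.

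\paragraph{The positive cone.}
This paragraph follows \cite{Lie89}. Identify $\mathfrak F\otimes\mathfrak F$ with the space of matrices on $\mathfrak F$, so that $Y\otimes Y'$ acts by $w\mapsto YwY'^{\,T}$. Let $\calP$ be the cone of positive semi-definite matrices. Two elements of $\calP$ have a non-negative scalar product. If $Y$ is real, then $Y\otimes Y$ preserves $\calP$. For $v,w\in\calP$ and real $Y,Y'$, the Cauchy--Schwarz inequality applied to $v^{1/2}Yw^{1/2}$ and $v^{1/2}Y'w^{1/2}$ gives
\begin{equation}\label{eq:CS}
2\,|\la v,(Y\otimes Y')w\ra|\le\la v,(Y\otimes Y)w\ra+\la v,(Y'\otimes Y')w\ra .
\end{equation}

The field $-hS^z$ can be absorbed into $K$. Expanding in powers of $V$ then shows that $e^{-t(H-hS^z)}$ preserves $\calP$ for $t\geq 0$. So does the projection onto the ground states of $H-hS^z$. Since $\calP$ spans the whole space, it contains a ground state. Keeping one non-zero diagonal block, we obtain a normalized ground state $\psi\in\calP$ in some sector $(N,N)$.

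\paragraph{Loop representation.}
Loop expansions of this kind go back to \cite{AL90,AN94}. Expand $Z_\beta=\tr e^{-\beta H^{\rm b}}$ in powers of the hopping, or do the same with $H$ on the open chain. This defines a probability measure $\bbP$ on $\beta$-periodic trajectories of the occupation numbers. Each hop across the bond $j$ has weight $t_j\,dt$, and there is a global factor $\exp(-\int V\,dt)$.

A site in the state $(1,1)$ or $(0,0)$ is a \emph{spin site}, with label $+$ or $-$ respectively. A site in the state $(1,0)$ or $(0,1)$ is a \emph{charge site}, also with label $+$ or $-$. The value of $V$ depends only on the types of the sites. A hop changes the type of both ends of its bond, in one of three ways.
\begin{enumerate}
\item Two spin sites with opposite labels become two charge sites with opposite labels. Each of the four choices of labels is realized by exactly one hop.
\item The reverse transition takes place.
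\item A spin site and a charge site exchange their positions and keep their labels, which are arbitrary.
\end{enumerate}
The \emph{skeleton} of a trajectory records the types and the hopping times, but not the labels.

Draw a vertical segment wherever a site is a spin site. At each hop, exactly one such segment ends on each side of the bond, and we join these two ends horizontally. The result is a family of disjoint simple closed curves, which we call \emph{loops}. Direct the segments labelled $+$ upwards and those labelled $-$ downwards. By the list above, an admissible labelling of the spin sites is the same thing as an orientation of the loops. Thus:
\begin{center}
\emph{given the skeleton, the loops are oriented independently and uniformly,\\ and independently of the labels of the charge sites.}
\end{center}
The net upward flux of the loops at time $0$ equals $2S^z$. Each loop crosses a bond in the direction in which the particle hops.

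\begin{lemma}\label{lem:tail}
On the open chain, let $\psi$ be the normalized ground state of a sector $(N,N)$ with $S^z=k\ge0$. For all $j$ and all $\mu\in\mathbb C$,
$$\|e^{2\mu M_j}\psi\|\le\exp\big(2k|\mu|+R|\mu|^2\big).$$
\end{lemma}

\begin{proof}
Condition $\bbP$ on the sector and on the skeleton. Each loop $\Gamma$ is either contractible or winds once around the time direction. Let $\varepsilon_\Gamma=\pm1$ be its orientation, with $+1$ meaning upwards for winding loops. The signs of the contractible loops are independent and uniform. Those of the winding loops are uniform subject to their sum being $2k$.

The variable $2M_j$ is the flux through a segment that starts at the left boundary. Since loops are simple curves, $2M_j=\sum_{\Gamma\in J}\varepsilon_\Gamma$ for a suitable convention on contractible loops. Here $J$ is a set of at most $R$ loops, determined by the skeleton. The mean of this sum lies in $[0,2k]$. Hoeffding's bound on exponential moments also holds for sampling without replacement \cite[Theorem~4]{Hoe63}. For real $x$ it shows that the conditional expectation of $e^{2xM_j}$ is at most $\exp(2k|x|+Rx^2/2)$. Average over the skeleton, let $\beta\to\infty$, and take $x=2\operatorname{Re}\mu$.
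\end{proof}

\paragraph{Observable on the open chain.}
For $\mu\in[0,1]$, define
$$X_j=c_j\exp\Big(\frac\mu2\sum_{i<j}z_i\Big),\qquad\text{so that}\qquad X_j\otimes X_j=(c_j\otimes c_j)\,e^{2\mu M_j}.$$
This operator lowers the spin at $j$ and carries a real exponential of the height. The height plays the role of the winding in \cite{BDS15}.

Write $a=\cosh\frac\mu2$, $s=\sinh\frac\mu2$ and $Y\vee Y'=Y\otimes Y'+Y'\otimes Y$. The \emph{flux} of the observable through a time slice is
\begin{equation}\label{eq:Psi}
\Psi=\Psi_0+\frac{2s}U\Psi_1,\qquad\Psi_0=\sum_j(-1)^jX_j\otimes X_j,\qquad\Psi_1=\sum_j(-1)^jt_j\,X_j\vee X_{j+1}.
\end{equation}
For $\mu=0$ it reduces to $S^-$.

\section{A local relation for the observable}\label{sec:relation}

This section concerns the open chain. Set $d_j=(-1)^{j+1}(t_j^2-t_{j-1}^2)$. Both end bonds have amplitude $t_+$, so
\begin{equation}\label{eq:d}
d_j\ge t_+^2-t_-^2>0\qquad\text{for all }1\le j\le R.
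\end{equation}
This is the only point at which the alternation enters the proof.

\begin{lemma}\label{lem:relation}
For $\mu\in[0,1]$,
$$[H,\Psi]=-\frac{2\sinh\mu}{U}\sum_jd_j\,X_j\otimes X_j+\frac{2s^2}U\,D,$$
where $D$ is a linear combination, with bounded coefficients, of the operators $(X_iz_{i\pm1})\vee X_{i'}$ with $|i-i'|\le2$.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq:KX}
[K,X_j]=t_{j-1}X_{j-1}(a+sz_j)+t_jX_{j+1}(a-sz_j).
\end{equation}
Only the two bonds containing $j$ contribute. The bond $(j,j+1)$ commutes with the exponential in $X_j$. It gives $t_jc_{j+1}\exp(\frac\mu2\sum_{i<j}z_i)=t_jX_{j+1}e^{-\mu z_j/2}$. For the other bond, write $b=c_{j-1}^\dagger c_j+c_j^\dagger c_{j-1}$ and $n_j=c_j^\dagger c_j$. Then
$$b\,c_je^{\mu z_{j-1}/2}=-e^{\mu/2}n_jc_{j-1},\qquad c_je^{\mu z_{j-1}/2}\,b=e^{-\mu/2}(1-n_j)c_{j-1}.$$
The difference is $-c_{j-1}e^{\mu z_j/2}$, and \eqref{eq:KX} follows.

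Let $K_2=K\otimes1+1\otimes K$ and
$$W=\sum_j(-1)^jt_j\big[(X_{j+1}z_j)\vee X_j+(X_jz_{j+1})\vee X_{j+1}\big].$$
Insert \eqref{eq:KX} into $[K_2,\Psi_0]=\sum_j(-1)^j[K,X_j]\vee X_j$. The terms proportional to $a$ cancel bond by bond, which leaves $[K_2,\Psi_0]=-sW$.

Next, $z_jX_j=-X_j$ and $X_jz_j=X_j$, while $z_i$ commutes with $X_j$ for $i\ne j$. Therefore $[V,\Psi_0]=0$ and
$$[V,X_j\otimes X_{j+1}]=\tfrac U2\big(X_j\otimes X_{j+1}z_j+X_jz_{j+1}\otimes X_{j+1}\big).$$
Summing gives $[V,\Psi_1]=\frac U2W$. The two multiples of $W$ cancel in $[H,\Psi]$, and we obtain $[H,\Psi]=\frac{2s}U[K_2,\Psi_1]$.

It remains to compute
$$[K_2,\Psi_1]=\sum_j(-1)^jt_j\big([K,X_j]\vee X_{j+1}+X_j\vee[K,X_{j+1}]\big).$$
The terms proportional to $s$ form $sD$. Among the terms proportional to $a$, the operator $X_{j-1}\vee X_{j+1}$ occurs twice with opposite coefficients. The others add up to
$$2a\sum_j(-1)^jt_j^2\big(X_j\otimes X_j+X_{j+1}\otimes X_{j+1}\big)=-2a\sum_jd_j\,X_j\otimes X_j .$$
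Since $4as=2\sinh\mu$, the lemma follows.
\end{proof}

Now fix $h\ge0$ and a normalized ground state $\psi\in\calP$ of $H-hS^z$. Put
$$G=H-hS^z-\calE_R(h),$$
so that $G\ge0$ and $G\psi=0$. The error $D$ contains extra factors $z_i$. Matrix elements between elements of $\calP$ involve cancellations, so inserting such a factor could increase them by a large ratio. The next proposition limits this effect.

\begin{proposition}\label{prop:harnack}
Let $v\in\calP$, $\mu\in[0,1]$ and $i=j\pm1$. Set $F_j=\la v,(X_j\otimes X_j)\psi\ra$ and $B_j=\|v\|\,\|e^{2\mu M_j}\psi\|$. For every integer $m\ge1$,
$$\la v,(X_jz_i\otimes X_jz_i)\psi\ra\le Cm^3F_j+Cm^22^{-m}B_j .$$
\end{proposition}

\begin{proof}
The quantity to be bounded is $u(0)$, where
$$u(t)=\la v,(X_j\otimes X_j)\,e^{-tG}\,\Pi_i\psi\ra\ge0 .$$
We bound the integral of $u$ first, and then use analyticity.

Conjugation by $e^{2\mu M_j}$ affects only one bond of $G$. Hence, for $t\in[0,1]$ and $0\le\lambda\le U/4$,
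\begin{equation}\label{eq:conj}
\big\|e^{2\mu M_j}\,e^{-t(G-\lambda\Pi_i)}\,e^{-2\mu M_j}\big\|\le C.
\end{equation}
Consider $\varphi(\lambda)=\la v,(X_j\otimes X_j)e^{-(G-\lambda\Pi_i)}\psi\ra$. Since $G\psi=0$, Duhamel's formula and \eqref{eq:conj} give
$$\varphi(0)=F_j,\qquad\varphi'(0)=\int_0^1u(t)\,dt,\qquad\varphi(U/4)\le CB_j.$$

The operator $G+\frac U4\Pi_i$ has the same form as $G$, with the interaction at $i$ removed. Its semigroup therefore preserves $\calP$. Expanding around it yields
$$\varphi(\lambda)=\sum_{n\ge0}\varphi_n\,\big(\tfrac U4+\lambda\big)^n\qquad\text{with }\varphi_n\ge0.$$
If $F_j=0$, then $\varphi$ vanishes identically and $\int_0^1u=0$. Otherwise, let $\nu$ be a random integer equal to $n$ with probability $\varphi_n(U/4)^n/F_j$. By Jensen's inequality,
$$\frac U4\,\frac{\varphi'(0)}{F_j}=\bbE\,\nu\le\log_2\bbE\,2^{\nu}=\log_2\frac{\varphi(U/4)}{F_j}\le\log_2\frac{CB_j}{F_j}.$$
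For $x>0$ we have $x\log_2(1/x)\le mx+2^{-m}$. In both cases it follows that
\begin{equation}\label{eq:int}
\int_0^1u(t)\,dt\le CmF_j+C2^{-m}B_j .
\end{equation}

We turn to the derivatives of $u$. We have $G^m\Pi_i\psi=O_m\psi$, where $O_m$ is the $m$-fold commutator of $H$ with $\Pi_i$. This operator is supported within distance $m$ of $i$, and each commutator involves only the terms of $H$ that meet the current support. Hence $\|O_m\|\le C^mm!$. Conjugation by $e^{2\mu M_j}$ increases this norm by a factor of at most $C^m$. Together with \eqref{eq:conj}, this gives $|u^{(m)}(t)|\le C_1^mm!\,B_j$ on $[0,1]$, for some $C_1\ge1$.

Let $t_*=1/(2C_1)$ and let $q$ be the Taylor polynomial of $u$ at $0$ of degree $m-1$. Then $|u-q|\le2^{-m}B_j$ on $[0,t_*]$. Markov's inequality for polynomials bounds $|q'|$ on this interval by $2m^2t_*^{-1}\max|q|$. So $|q|\ge\frac12\max|q|$ on a subinterval of length $t_*/(4m^2)$. Consequently,
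$$u(0)=q(0)\le Cm^2\int_0^{t_*}|q|\,dt\le Cm^2\Big(\int_0^1u\,dt+2^{-m}B_j\Big),$$
and we conclude with \eqref{eq:int}.
\end{proof}

\section{Proof of Theorem~\ref{thm:gain}}\label{sec:proof}

A magnetized ground state has an excitation of energy exactly $h$, obtained by rotating its total spin. This excitation prevents the observable from decaying faster than $e^{-ht}$. The local relation, on the other hand, forces a faster decay.

\begin{proposition}\label{prop:key}
Let $h>0$ be small enough, and let $R\le h^{-2-2\kappa}$ be even. Then $H-hS^z$ has no ground state $\psi\in\calP$ in a sector $(N,N)$ whose magnetization $k=N-R/2$ satisfies $1\le k\le h^{-1-\kappa}$.
\end{proposition}

\begin{proof}
Suppose that $\psi$ is such a state, with $\|\psi\|=1$. For $t\ge0$, define
$$v(t)=e^{-tG}\sum_i(c_i\otimes c_i)\psi\in\calP,\qquad F_\mu(t)=\sum_j\big\la v(t),(c_j\otimes c_j)e^{2\mu M_j}\psi\big\ra .$$
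Then $\|v(t)\|\le R$. The function $\mu\mapsto F_\mu(t)$ is entire, and it is non-negative for real $\mu$. Choose
$$\mu_0=h^{1-\kappa},\qquad B=\exp(10h^{-4\kappa}),\qquad m=\lceil h^{-5\kappa}\rceil,\qquad\tau=m/\mu_0 .$$
We have $k\mu_0\le h^{-2\kappa}$ and $R\mu_0^2\le h^{-4\kappa}$. For small $h$, Lemma~\ref{lem:tail} thus gives
\begin{equation}\label{eq:B}
|F_\mu(t)|\le\sum_j\|v(t)\|\,\|e^{2\mu M_j}\psi\|\le B\qquad\text{for }|\mu|\le3\mu_0,\ t\ge0 .
\end{equation}
We will obtain incompatible bounds on $\Phi(\mu)=\int_\tau^{\tau+1}F_\mu(t)\,dt$ at $\mu=0$.

\medbreak\noindent\emph{Lower bound.}
All the numbers $\la(c_i\otimes c_i)\psi,e^{-tG}(c_j\otimes c_j)\psi\ra$ are non-negative. Inserting the signs $(-1)^{i+j}$ can only decrease their sum, so
$$F_0(t)\ge\la S^-\psi,e^{-tG}S^-\psi\ra=e^{-ht}\|S^-\psi\|^2\ge2k\,e^{-ht}.$$
Here we used $[G,S^-]=hS^-$ and $[S^+,S^-]=2S^z$. Since $h\tau=h^\kappa m$,
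\begin{equation}\label{eq:lower}
\Phi(0)\ge\exp(-h^\kappa m-h).
\end{equation}

\noindent\emph{Decay of the observable.}
Fix $\mu\in[\mu_0,2\mu_0]$ and set $f(t)=\la v(t),\Psi\psi\ra$, which is real. By \eqref{eq:CS} and \eqref{eq:Psi},
\begin{equation}\label{eq:flux}
|f(t)|\le CF_\mu(t).
\end{equation}
Since $\Psi$ lowers $S^z$ by one and $G\psi=0$,
$$f'(t)=-\la v(t),[H,\Psi]\psi\ra-hf(t).$$
Insert Lemma~\ref{lem:relation}. By \eqref{eq:d}, the main term contributes at least $c\mu F_\mu(t)$. By \eqref{eq:CS}, Proposition~\ref{prop:harnack} and \eqref{eq:B},
$$|\la v(t),D\psi\ra|\le Cm^3F_\mu(t)+C\epsilon,\qquad\text{where }\epsilon=m^22^{-m}B .$$
Both $\mu m^3=O(h^{1-16\kappa})$ and $h/\mu\le h^\kappa$ tend to $0$ with $h$. For small $h$, we deduce that
\begin{equation}\label{eq:ode}
f'(t)\ge c\mu_0F_\mu(t)-\epsilon\ge\rho|f(t)|-\epsilon\qquad\text{for all }t\ge0,
\end{equation}
where $\rho=c'\mu_0$ and the second inequality uses \eqref{eq:flux}.

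If $f$ exceeded $\epsilon/\rho$ at some time, then \eqref{eq:ode} would make it grow exponentially from then on. This is impossible, because $|f|\le CB$. Also, $y=-f-\epsilon/\rho$ satisfies $y'\le-\rho y$. Therefore
$$|f(t)|\le\epsilon/\rho+CBe^{-\rho t}.$$
Integrating the first inequality in \eqref{eq:ode} over $[\tau,\tau+1]$ bounds the mass of the observable by its flux:
$$c\mu_0\,\Phi(\mu)\le f(\tau+1)-f(\tau)+\epsilon\le C\epsilon/\mu_0+CBe^{-c'm}.$$
As $h\to0$, both $\log B$ and $\log(1/\mu_0)$ are $o(m)$. Hence
\begin{equation}\label{eq:small}
0\le\Phi(\mu)\le e^{-cm}\qquad\text{for all }\mu\in[\mu_0,2\mu_0].
\end{equation}

\noindent\emph{Removing the exponential weight.}
The entire function $\Phi$ is bounded by $B$ on the disc of radius $3\mu_0$. Let $\theta>0$ be the harmonic measure of the slit, seen from $0$, in this disc slit along $[\mu_0,2\mu_0]$. By scale invariance, $\theta$ is an absolute constant. The maximum principle for $\log|\Phi|$ and \eqref{eq:small} give
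$$\Phi(0)\le B\,e^{-c\theta m}\le e^{-c\theta m/2}.$$
For small $h$, this contradicts \eqref{eq:lower}.
\end{proof}

We can now prove Theorem~\ref{thm:gain}. Assume that $g(h)>h^{2+\kappa}$ for all small $h$. Then there are arbitrarily small $h$ with $g(2h)\le16g(h)$, since otherwise $g(2^{-n})=O(16^{-n})$. Fix such an $h$, and let $R$ be the least even integer with $Rg(h)\ge C_0+1$. For small $h$ we have $Rg(h)\le C_0+2$, and so $R\le h^{-2-2\kappa}$.

Let $\psi\in\calP$ be a ground state of $H-hS^z$ in a sector $(N,N)$, and let $k$ be its magnetization. By \eqref{eq:cut},
$$\calE_R(0)-hk\le\calE_R(h)\le\calE_R(0)-1,$$
so $k\ge1$. Using $\psi$ as a trial state for the field $2h$, we also find
$$hk\le\calE_R(h)-\calE_R(2h)\le\calE_R(0)-\calE_R(2h)\le16Rg(h)+C_0\le C.$$
Thus $k\le h^{-1-\kappa}$ for small $h$. This contradicts Proposition~\ref{prop:key} and completes the proof.

\section{Proofs of the remaining theorem and corollary}\label{sec:proof2}

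We now work with $H^{\rm b}$ on the ring, and with the measure $\bbP$ on the space-time torus of size $L\times\beta$. Let $E^{\rm b}$ be the lowest eigenvalue of $H^{\rm b}$. If the Hermitian part of an operator $H'$ is at least $E^{\rm b}-\delta$, then $\|e^{-\beta H'}\|\le e^{-\beta(E^{\rm b}-\delta)}$, and so
\begin{equation}\label{eq:pert}
|\tr e^{-\beta H'}|\le4^Le^{\beta\delta}Z_\beta .
\end{equation}

\paragraph{Reflection positivity.}
The law of the skeleton is invariant and reflection positive for two kinds of reflections. The first kind is in a pair of opposite time slices. Given the occupation numbers on these slices, the two halves are independent and their laws are mirror images.

The second kind is in the vertical lines through the midpoints of two opposite bonds. Such a reflection preserves the amplitudes $t_j$. Condition on the times, copies and directions of all hops across the two bonds. The two halves are again independent. Their laws are exchanged by the reflection combined with the exchange of particles and holes in both copies, and the latter operation does not change the skeleton.

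We may therefore use the \emph{chessboard estimate} \cite{FILS78,Bis09}, in the following form. Tile the torus by $n$ equal rectangular blocks whose sides lie on such lines, with an even number of blocks in each direction. Let $A$ be an event depending on the skeleton in a closed reference block. Let $\theta_bA$ be its image in the block $b$ under successive reflections, and put $\zeta(A)=\bbP(\bigcap_b\theta_bA)^{1/n}$. Then, for any set $I$ of blocks and any such events $A_b$,
\begin{equation}\label{eq:chess}
\bbP\Big(\bigcap_{b\in I}\theta_bA_b\Big)\le\prod_{b\in I}\zeta(A_b).
\end{equation}

Fix an integer $r\geq 1$ and a real $T\ge1$. Take $L\in6r\mathbb N$ and $\beta\in6T\mathbb N$. We use \emph{wide} blocks, of width $3r$ and height $T$, and \emph{tall} blocks, of width $r$ and height $3T$. A wide block is \emph{crossed} if an arc of a loop joins its bottom to its top inside the block. A tall block is crossed if such an arc joins its left side to its right side.

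\begin{lemma}\label{lem:cross}
Let $h>0$ and $L\ge rT$, and let $\beta$ be large enough. In any tiling by blocks of one shape, the probability that $p$ given blocks are all crossed is at most $\zeta_*^{\,p}$, where
$$\zeta_*=Cr^2e^{-hT/2+3rTg(h)}+C(rT)^2e^{-cr/T}+Ce^{-rT}.$$
The constant $C$ may be chosen independently of $h$, $r$, $T$ and $L$.
\end{lemma}

\begin{proof}
By \eqref{eq:chess} and a union bound, it suffices to cover the crossing event by events whose values of $\zeta$ sum to at most $\zeta_*$. The number $n$ of blocks tends to infinity with $\beta$, so the factor $4^L$ in \eqref{eq:pert} is harmless.

\medbreak\noindent\emph{Wide blocks.}
Specify the sites at which the arc meets the bottom and the top. This gives $9r^2$ events; let $A$ be one of them. On $\bigcap_b\theta_bA$, the arcs in each column of blocks join up into a loop that winds once in time. There are $\ell=L/(3r)$ columns. Averaging over orientations, the conditional expectation of $e^{\beta hS^z}$ given such a skeleton is at least $(e^{\beta h/2}/2)^\ell$. On the other hand, \eqref{eq:cut} and \eqref{eq:pert} give
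$$\bbE\,e^{\beta hS^z}\le4^Le^{\beta(Lg(h)+C_0)}.$$
Since $n=\ell\beta/T$ and $L\ge rT$, we obtain $\zeta(A)\le Ce^{-hT/2+3rTg(h)}$.

\medbreak\noindent\emph{Tall blocks.}
Here $\beta L=3rTn$. First let $A$ be the event that the left side of the block is traversed by more than $n_0$ hops. On $\bigcap_b\theta_bA$, the torus contains at least $n_0n/2$ hops. Apply \eqref{eq:pert} with all amplitudes multiplied by $e$. This shows that the exponential of the number of hops has expectation at most $4^Le^{C\beta L}$. Hence $\zeta(A)\le e^{-rT}$ for $n_0=\lceil C_2rT\rceil$, with $C_2$ large. The same holds for the right side.

If neither event occurs, specify the ranks, in time order, of the two hops by which the arc meets the left and right sides. This gives $n_0^2$ events; let $A$ be one of them. Horizontally adjacent blocks see the same hops on their common side. Therefore, on $\bigcap_b\theta_bA$, each of the $\ell'=\beta/(3T)$ rows contains a loop that winds once in space.

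We detect these loops by an imaginary gauge field, as in \cite{MS77,KT92}. Let $J$ be the number of hops to the right minus the number of hops to the left. It equals $L$ times the total spatial winding of the oriented loops. For $\alpha\in(0,1]$, the conditional expectation of $e^{\alpha J}$ given a skeleton in $\bigcap_b\theta_bA$ is thus at least $(e^{\alpha L}/2)^{\ell'}$.

Moreover, $Z_\beta\,\bbE e^{\alpha J}=\tr e^{-\beta H'}$, where $H'$ has amplitudes $t_je^{\pm\alpha}$ in the two directions. The Hermitian part of $H'$ has amplitudes $t_j\cosh\alpha$, so \eqref{eq:pert} applies with $\delta=C\alpha^2L$. Since $n=\ell'L/r$, we obtain
$$\zeta(A)\le C\exp(-\alpha r+3C\alpha^2rT).$$
Choosing $\alpha$ to be a small multiple of $1/T$ gives $\zeta(A)\le Ce^{-cr/T}$.
\end{proof}

\begin{proof}[Theorem~\ref{thm:gap}]
For $U=0$, every one-particle energy has modulus at least $|t_+-t_-|$, and the claim is clear. The substitution leading to \eqref{eq:two} exchanges $U$ with $-U$ and $N_\downarrow$ with $L-N_\downarrow$. We may therefore assume that $U>0$.

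Choose a small $h$ with $g(h)\le h^{2+\kappa}$, as Theorem~\ref{thm:gain} allows. Let $T=h^{-1-\kappa/4}$, and let $r$ be the least odd integer above $h^{-1-\kappa/2}$. Then $3rg(h)\le h/4$, while $hT$ and $r/T$ are at least $h^{-\kappa/4}$. Thus $\zeta_*\to0$ as $h\to0$ along such values. Fix $h$ so small that
$$8\,(4\zeta_*^{1/6})^{1/25}\le e^{-1}.$$
Let $L_0\ge rT$ be an odd multiple of $6r$, and let $L$ be a multiple of $L_0$.

\medbreak\noindent\emph{Loops do not wind in time.}
Divide the torus into cells of size $r\times T$, and set $\ell=\beta/T$. Suppose that some loop has non-zero winding in time. Then it visits all cells of a self-avoiding path of $\ell$ cells that starts in the first row, where consecutive cells share at least a corner. There are at most $L8^\ell$ such paths.

From each path, select $\ell_1=\lceil\ell/25\rceil$ cells whose $3\times3$ neighbourhoods are disjoint. The loop leaves each of these neighbourhoods. In doing so, it crosses the top or bottom row of the neighbourhood, which is a wide block, or its left or right column, which is a tall block. There are $4^{\ell_1}$ choices of these blocks. They belong to six tilings, three for each shape, so one tiling contains at least $\ell_1/6$ of them. By Lemma~\ref{lem:cross}, for large $\beta$,
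$$\bbP(\text{some loop winds in time})\le L\,8^\ell\,(4\zeta_*^{1/6})^{\ell_1}\le Le^{-\beta/T}.$$
If $S^z\ne0$, then some loop winds in time. Let $E^{\rm b}(N,N')$ be the lowest energy of $H^{\rm b}$ in the sector $(N,N')$. Letting $\beta\to\infty$, we get
\begin{equation}\label{eq:spin}
E^{\rm b}(N,N)\ge E^{\rm b}+1/T\qquad\text{for all }N\ne L/2 .
\end{equation}

\noindent\emph{The other sectors.}
We use a standard consequence of spin reflection positivity \cite{Lie89,Tia98}. Expanding in powers of $V$ writes $e^{-\beta H^{\rm b}}$ as an integral, against a positive measure, of operators $Y\otimes Y$. Each $Y$ is real and conserves the particle number. The Cauchy--Schwarz inequality for this integral gives
$$\big(\tr_{N,N'}e^{-\beta H^{\rm b}}\big)^2\le\tr_{N,N}e^{-\beta H^{\rm b}}\cdot\tr_{N',N'}e^{-\beta H^{\rm b}}.$$
Hence $2E^{\rm b}(N,N')\ge E^{\rm b}(N,N)+E^{\rm b}(N',N')$. By \eqref{eq:spin}, every sector other than $(\frac L2,\frac L2)$ satisfies
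$$E^{\rm b}(N,N')\ge E^{\rm b}+\frac1{2T}.$$
In particular, $E^{\rm b}=E^{\rm b}(\frac L2,\frac L2)$.

Finally, we return to fermions. For any vector $\phi$, let $|\phi|$ be obtained by taking moduli in the occupation basis. Then $\la\phi,H\phi\ra\ge\la|\phi|,H^{\rm b}|\phi|\ra$. So in each sector the lowest energy of $H$ is at least that of $H^{\rm b}$. In the sector $(\frac L2,\frac L2)$ the two matrices coincide. This proves the theorem with $\gamma=1/(2T)$.
\end{proof}

\begin{proof}[Corollary~\ref{cor}]
By Theorem~\ref{thm:gap}, an eigenspace whose energy is less than $\gamma$ above the minimum lies in the sector $N_\uparrow=N_\downarrow=L/2$. Both $z$-components vanish on this eigenspace, and it is invariant under both actions of $SU(2)$. These actions are therefore trivial on it. The ground state $\psi_L$ is unique by the Perron--Frobenius theorem in that sector.

If $A$ shifts the particle numbers, then $A\psi_L$ lies in another sector. Consequently $\la A\psi_L,[H,A]\psi_L\ra\ge\gamma\|A\psi_L\|^2$. Both sides are expectations of local operators, so the inequality passes to the limit.
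\end{proof}

\end{document}
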